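\documentclass[10pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{fullpage}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{theorem}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\bA}{\mathbf{A}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
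\newcommand{\fn}{\mathfrak{n}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\rB}{\mathrm{B}}
\newcommand{\RG}{\mathrm{R}\Gamma}
\newcommand{\Cech}{\check{\mathrm{C}}}
\newcommand{\Ber}{\operatorname{Ber}}
\newcommand{\BM}{\mathrm{BM}}
\newcommand{\Der}{\operatorname{Der}}
\newcommand{\DR}{\mathrm{DR}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Loc}{\mathrm{Loc}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\per}{\operatorname{per}}
\newcommand{\Perf}{\mathrm{Perf}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Vect}{\mathrm{Vect}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\defterm}[1]{\textbf{\emph{#1}}}

\begin{document}
\title{Virtual classes as volumes}
\author{Claude}
\date{Autonomous unpublished manuscript}
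\begin{abstract}
We define the integral of a volume form on a projective derived scheme whose cotangent complex has amplitude $[-2,0]$. For an oriented $(-2)$-shifted symplectic derived scheme of virtual dimension zero we prove that the symplectic volume equals the degree of the virtual class of Borisov--Joyce and Oh--Thomas. In arbitrary virtual dimension we recover the virtual class from the stationary phase expansion of $e^{\omega/\hbar}$. As applications, we obtain a residue formula for local Donaldson--Thomas invariants of Calabi--Yau fourfolds and evaluate torsion volume forms in the $B$-model and in four-dimensional BF theory.
\end{abstract}
\maketitle

\section*{Introduction}

\subsection*{Volumes of derived schemes}

A volume form on a derived scheme $X$ is a trivialization of the line bundle $\det(\bL_X)$. Naef and Safronov \cite{NS23} construct volume forms on mapping stacks, using Reidemeister--Turaev torsion, and on certain shifted symplectic stacks. One of their motivations comes from the work of Witten \cite{Wit91} and Costello \cite{Cos11}: the partition function of a cotangent field theory should be the volume of a moduli space. This raises two questions. What is the volume of a derived scheme? Does it give the numbers which the field theory is supposed to count?

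If $X$ is quasi-smooth, then $\det(\bL_X)[\dim X]$ is the dualizing complex, and Grothendieck duality answers the first question. This fails as soon as there are higher obstructions. For instance, on $\Spec\bC[p]$ with $\deg p=-2$ the dualizing complex is not a shift of a line bundle. Our first result is that volume forms can nevertheless be integrated one step beyond the quasi-smooth range.

\begin{theorem}[See Theorem \ref{thm:integral}]
Let $f\colon X\rightarrow T$ be a projective morphism whose cotangent complex is perfect of amplitude $[-2,0]$. There is a canonical map
\[\int_f\colon f_*\det(\bL_f)[\dim f]\longrightarrow\cO_T.\]
It commutes with base change and satisfies the Fubini theorem. If $f$ is quasi-smooth, it exhibits $\det(\bL_f)[\dim f]$ as the relative dualizing complex.
\end{theorem}

The integral comes from the highest weight part of the local cohomology of a deformation to the normal bundle. The range is optimal: there is no such integral in amplitude $[-3,0]$ (Example \ref{ex:sharp}).

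\subsection*{Symplectic volumes}

The main examples of amplitude $[-2,0]$ are the $(-2)$-shifted symplectic derived schemes of \cite{PTVV}, such as moduli spaces of stable sheaves on Calabi--Yau fourfolds. When such an $X$ is oriented, it has a virtual class $[X]^{\vir}$, which defines the Donaldson--Thomas invariants of fourfolds. Borisov and Joyce \cite{BJ17} construct it by gluing real halves of Darboux charts. Oh and Thomas \cite{OT23} construct it by applying a square root Euler class to an isotropic cone, and they compare the two constructions in \cite{OT2}.

The orientation required in both constructions is a square root of the determinant of the symplectic form. So, it is a volume form $\vol_X$, the derived analog of the Liouville form. The main theorem of this paper computes its integral.

\begin{theorem}[See Theorem \ref{thm:main}]
Let $X$ be a projective oriented $(-2)$-shifted symplectic derived scheme of virtual dimension zero. Then
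\[\int_X\vol_X=\deg\,[X]^{\vir}.\]
\end{theorem}

Like Behrend's formula for threefolds \cite{Beh09}, this writes the virtual count as the integral of a locally defined density. The left-hand side involves no cones and no real structures, and it depends on the symplectic form only through its determinant. In particular, the count is controlled by families which are not symplectic (Proposition \ref{prop:families}). For an isolated point the theorem becomes a formula for the multiplicity as a Grothendieck residue (Proposition \ref{prop:residue}).

\subsection*{Stationary phase}

We deduce the theorem from a statement valid in every virtual dimension and without properness. We expand $e^{\omega/\hbar}$ by stationary phase and obtain a series of distributional forms, in the spirit of the integral forms of Bernstein--Leites \cite{BL77} and of the Thom form of Mathai--Quillen \cite{MQ86}.

\begin{theorem}[See Theorem \ref{thm:main} for the precise statement]
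Let $X$ be a quasi-projective oriented $(-2)$-shifted symplectic derived scheme of virtual dimension $d$. The normalized expansion of $e^{\omega/\hbar}$ is a series of cocycles $\nu_0+\hbar\nu_1+\dots$ whose leading term is a constant multiple of $\vol_X$. The class of $\nu_j$ in $\rH^{\BM}_d(X)$ is $[X]^{\vir}$ if $2j=d$, and it is zero otherwise.
\end{theorem}

The closest earlier work is due to Pridham \cite{Pri18}. He relates the right de Rham complex of $\det(\bL_X)$ to Borel--Moore homology and thereby attaches homology classes to solutions of the quantum master equation on $X$. For dg manifolds with a \emph{strict} symplectic structure he identifies these classes with $\hbar^{d/2}(1+O(\hbar^2))$ times the Borisov--Joyce class. The shape of the theorem above is his. Our contribution is to prove a comparison for all quasi-projective $X$ and to identify the leading term with an intrinsically defined integral. We work with the symplectic form directly and do not compare our expansion with his quantizations.

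The difficulty is that neither side can be computed locally on $X$, while a moduli space need not have a global Darboux chart (see \cite[Introduction]{OT23}). A global chart does exist on an affine Jouanolou torsor over $X$, but passing to the torsor destroys the coherent cohomology in which the volume lives. We therefore construct a chart which also records the descent data. In this chart the volume is the leading coefficient of a Gaussian, while the class of the whole Gaussian is a homotopy invariant that can be compared with the square root Euler class.

\subsection*{Partition functions}

The integral applies to the torsion volume forms of \cite{NS23} whenever the mapping stack is a scheme of amplitude $[-2,0]$. For a smooth projective variety $Y$ we find that the volume of the space of maps from the $2$-torus to $Y$ is $\chi(Y)$, the genus one partition function of the $B$-model (Proposition \ref{prop:loops}). For a closed oriented $4$-manifold of Euler characteristic zero we find that, on the good locus of the character stack, the torsion volume is the virtual count of flat connections up to a fourth root of unity (Proposition \ref{prop:BF}). We do not treat Artin stacks.

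\subsection*{Notation}

We work over $\bC$ and use cohomological gradings.
\begin{itemize}
\item Derived schemes are almost of finite type and quasi-projective, i.e.\ they admit a closed immersion into a smooth quasi-projective variety. A morphism $X\rightarrow T$ is projective if it factors through a closed immersion into $T\times Q$ with $Q$ a smooth projective variety. A derived scheme with projective truncation $t_0(X)$ is projective as soon as an ample line bundle extends to it; for moduli of stable sheaves, determinant line bundles do.
\item We write $\dim f=\rk\bL_f$, which we assume to be constant, and $\cK_f=\det(\bL_f)[\dim f]$.
\item For a closed subset $Z$ of a smooth variety $U$ of dimension $n$ we denote by $\rH^j_Z(U)\cong\rH^{\BM}_{2n-j}(Z)$ algebraic de Rham cohomology with supports. Algebraic cycles are identified with their classes, and traces are normalized so that a point has degree $1$.
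\item $R[z]$ denotes the free graded-commutative $R$-algebra on a graded projective module spanned by elements $z$.
\end{itemize}

\section{Preliminaries}

In this section we collect the facts about determinants, de Rham algebras and virtual classes that are used later.

\subsection{Determinants}

A determinant functor on an exact $\infty$-category $\cE$ with values in a Picard groupoid $\mathcal{P}$ is a functor $\cE^\sim\rightarrow\mathcal{P}$ with associative and commutative additivity isomorphisms for fiber sequences. Equivalently, it is a map of spectra $\mathrm{K}(\cE)\rightarrow\mathcal{P}$ \cite{Del87,MTW15}. We only consider isomorphisms of line bundles up to homotopy.

\begin{prop}\label{prop:detunique}
Let $X$ be a derived scheme and let $\cE$ be either $\Perf(X)$ or its subcategory of complexes of amplitude $[-1,0]$. An isomorphism between the restrictions to $\Vect(X)$ of two determinant functors on $\cE$ extends uniquely to $\cE$.
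\end{prop}
\begin{proof}
As $X$ has an ample line bundle, every connective perfect complex receives a map from a vector bundle which is surjective on $\rH^0$. By the resolution theorem and the theorem of the heart for exact $\infty$-categories \cite{Sau23}, the map $\mathrm{K}(\Vect(X))\rightarrow\mathrm{K}(\cE)$ is an equivalence.
\end{proof}

Let $N$ be a perfect complex of amplitude $[-1,0]$ on $X$. Denote by $\Gamma(N)$ the local cohomology of $\Sym(N)$ along the zero section of $\Spec\Sym(N)$. It is graded by weight. Locally we have $\Sym(N)=\cO_X[B_1,\dots,B_r,P_1,\dots,P_m]$ with $\deg B_a=0$ and $\deg P_j=-1$, and
\[\Gamma(N)=\cO_X[P]\otimes\rH^r_{(B)}(\bC[B])[-r].\]
So, the highest weight of $\Gamma(N)$ is $m-r=-\rk N$. The part $\cT(N)$ of this weight is locally free on the generator
\begin{equation}\label{eq:generator}
\frac{P_1\cdots P_m}{B_1\cdots B_r}.
\end{equation}

\begin{lm}\label{lm:topweight}
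There is a canonical isomorphism $\cT(N)\cong\det(N[1])[-\rk N]$, compatible with pullbacks.
\end{lm}
\begin{proof}
Let $N'\rightarrow N\rightarrow N''$ be a fiber sequence. The inclusion $\cT(N')\rightarrow\Gamma(N')$ of the highest weight is linear over $\Sym(N')$, which acts on the source through $\cO_X$. Induce it along $\Sym(N')\rightarrow\Sym(N)$ and take local cohomology. This gives a map $\cT(N')\otimes\Gamma(N'')\rightarrow\Gamma(N)$. In the highest weight it multiplies the generators \eqref{eq:generator}, so there it is an isomorphism. These isomorphisms make $\cT$ a determinant functor. For a vector bundle $N$ we have $\cT(N)=\det(N)^{-1}[-\rk N]$, and we conclude by Proposition \ref{prop:detunique}.
\end{proof}

\subsection{De Rham algebras}\label{sect:deRham}

For a closed immersion $g\colon X\rightarrow U$ of derived schemes let $\cD_{X/U}$ be the Hodge-filtered derived de Rham algebra, which we do not complete. It is the value at $\cO_X$ of the left adjoint to the functor $\gr^0$ on filtered $\cO_U$-algebras (see \cite{Rak20} and \cite[Section 4.3]{GH25}). Suppose $U=\Spec R$ and $\cO_X=R[z]$ is semi-free with differential $\delta$. Then $\cD_{X/U}$ is the free cdga $R[z,Dz]$, filtered by the powers of the kernel of the map to $R[z]$ given by $Dz\mapsto\delta z$. We will use the following properties.
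\begin{itemize}
\item After forgetting the filtration, $\cO_U\rightarrow\cD_{X/U}$ is a quasi-isomorphism. Its inverse is the retraction $\rho$ which kills $z$ and $Dz$.
\item We have $\gr\cD_{X/U}=\Sym(\bL_{X/U}[-1])$.
\item The construction commutes with base change, and $\cD_{X/U}\otimes_{\cD_{Y/U}}\cO_Y\cong\cD_{X/Y}$ for closed immersions $X\rightarrow Y\rightarrow U$.
\end{itemize}
The Rees algebra $\cR_{X/U}=\bigoplus_j\Fil^j\,t^{-j}$ is the algebra of functions on the deformation to the normal bundle. This space contains $X\times\bA^1$ as a closed subscheme.

\begin{defn}
A morphism is \defterm{2-quasi-smooth} if its cotangent complex is perfect of amplitude $[-2,0]$.
\end{defn}

\begin{lm}\label{lm:localmodel}
Let $\Spec A\rightarrow\Spec R$ be a 2-quasi-smooth closed immersion. Suppose $\bL_{A/R}\otimes_A\rH^0(A)$ is presented as a complex $F^\vee\rightarrow E^\vee$ in degrees $-2,-1$, where $E$ and $F$ come from projective $R$-modules. After localizing $R$ near $\Spec A$, there is a quasi-isomorphism $R[\xi,p]\rightarrow A$ which induces this presentation. Here $\xi$ spans $E^\vee[1]$ and $p$ spans $F^\vee[2]$.
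\end{lm}
\begin{proof}
Let $I$ be the fiber of $R\rightarrow A$. By the Hurewicz theorem for the cotangent complex, $\rH^{-1}(\bL_{A/R})=\rH^0(I)\otimes\rH^0(A)$. Lift the map from $E^\vee$ to a map $E^\vee\rightarrow I$. This defines $R[\xi]\rightarrow A$, which is an isomorphism on $\rH^0$ after localization, by Nakayama's lemma. Its cotangent complex restricts to $F^\vee[2]$. The same argument applied to the fiber of $R[\xi]\rightarrow A$ adjoins the generators $p$. The resulting map is an isomorphism on $\rH^0$ with vanishing cotangent complex, so it is a quasi-isomorphism.
\end{proof}

In such a model we write $\delta\xi=s$ and $\delta p=\kappa$, and we put $B=s-D\xi$ and $P=\kappa-Dp$.

\subsection{Virtual classes}\label{sect:virtual}

Let $(X,\omega)$ be a $(-2)$-shifted symplectic derived scheme of dimension $d$. It is 2-quasi-smooth, and the isomorphism $\omega^\sharp\colon\bT_X[2]\rightarrow\bL_X$ has a determinant $\det(\omega^\sharp)\in\rH^0(X,\det(\bL_X)^{\otimes2})$. This is the squared volume form of \cite[Section 2.3]{NS23}.

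\begin{defn}
A \defterm{symplectic volume form} on $X$ is a volume form $\vol_X$ with $\vol_X^{\otimes2}=\det(\omega^\sharp)$.
\end{defn}

Square roots form a $\mu_2$-torsor, so $\vol_X$ is determined by its restriction to $t_0(X)$. This restriction is an orientation in the sense of \cite{BJ17,OT23,Par21}, up to a constant which depends only on $d$ and equals $1$ for $d=0$. We use the two terms interchangeably.

We need the following facts about the virtual class, with rational coefficients.
\begin{enumerate}
\item[(V1)] Let $E$ be an oriented orthogonal bundle of rank $2k$ with an isotropic section $s$. There is a bivariant class $\sqrt{e}(E,s)$ of codimension $k$ supported on the zero scheme of $s$. If $s$ is a section of a maximal isotropic subbundle $\Lambda$, this class is the localized top Chern class $e(\Lambda,s)$ times the sign of $\Lambda$ with respect to the orientation. See \cite[Section 3]{OT23}, \cite{KP20} and \cite[Section 1.1]{Par21}; the unlocalized class is due to Edidin and Graham \cite{EG95}.
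\item[(V2)] There is an operator $\sqrt{0^!_E}$ on isotropic cones in $E$. If $s$ is an isotropic section on a smooth variety $S$ with zero scheme $Z$, then $\sqrt{0^!_E}[C_{Z/S}]=\sqrt{e}(E,s)\cap[S]$ \cite[Section 3]{OT23}.
\item[(V3)] Choose a self-dual resolution $V\rightarrow E\rightarrow V^\vee$ of $\bT_X|_{t_0(X)}$. Then $[X]^{\vir}$ is obtained by pulling back the intrinsic normal cone to $E$ and applying $\sqrt{0^!_E}$. As an operation on cycles in the cone stack of an oriented symmetric complex, this is independent of the resolution and commutes with flat pullback \cite[Section 1]{Par21}. For odd $d$ the virtual class is zero.
\end{enumerate}

\section{Integration}

In this section we construct the integral of a volume form.

\subsection{Fundamental classes}

Let $g\colon X\rightarrow U$ be a 2-quasi-smooth closed immersion and $e=\dim g$. Let $\cI_{X/U}$ be the local cohomology of $\cR_{X/U}$ along $X\times\bA^1$. It is a graded $\cO_U[t]$-module, where $t$ has weight $-1$, and
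\[\cI_{X/U}/(t)=g_*\Gamma(\bL_g[-1]),\qquad\cI_{X/U}/(t-1)=\underline{\RG}_X(\cO_U).\]
In the model of Lemma \ref{lm:localmodel} the Rees algebra is freely generated over $R[t]$ by $\xi,p$ in weight $0$ and by $B,P$ in weight $1$. The subset $X\times\bA^1$ is cut out by $B$. So, $\cI_{X/U}$ has no weights greater than $e$. Its weight $e$ part is therefore unchanged by reduction modulo $t$, and by Lemma \ref{lm:topweight} it is $g_*\cK_g$.

\begin{defn}
The \defterm{fundamental class} of $g$ is the composite
\[\tau_g\colon g_*\cK_g\cong(\cI_{X/U})_e\longrightarrow\cI_{X/U}/(t-1)=\underline{\RG}_X(\cO_U).\]
We use the same notation for the induced map to $\cO_U$.
\end{defn}

\begin{prop}\label{prop:fubiniclosed}
Fundamental classes commute with base change. If $f\colon X\rightarrow Y$ and $g\colon Y\rightarrow U$ are 2-quasi-smooth closed immersions, then $\tau_{gf}=\tau_g\circ g_*(\tau_f\otimes\cK_g)$.
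\end{prop}
\begin{proof}
Rees algebras and local cohomology commute with base change, which gives the first claim.

The fiber of $\cR_{Y/U}\rightarrow\cO_Y[t]$ is locally built from free modules on generators of positive weight. So, the inclusion of the highest weight extends uniquely to a map of $\cR_{Y/U}$-modules
\[\cK_g[t]\longrightarrow\cI_{Y/U},\]
where $\cR_{Y/U}$ acts on the source through $\cO_Y[t]$. Induce this map along $\cR_{Y/U}\rightarrow\cR_{X/U}$ and take local cohomology along $X\times\bA^1$. This subset lies in the preimage of $Y\times\bA^1$, so we obtain a map
\[\cK_g\otimes\cI_{X/Y}\longrightarrow\cI_{X/U}.\]
In the highest weight it is the additivity isomorphism from the proof of Lemma \ref{lm:topweight}. At $t=1$ it is $\underline{\RG}_X(\tau_g)$. This proves the second claim.
\end{proof}

\begin{example}\label{ex:explicit}
Let $X=\Spec R[\xi,p]$ with $R$ discrete, and factor $g$ through $Y=\Spec R[\xi]$. For $X\rightarrow Y$ there are no variables $B$, and $\rho(P_j)=\kappa_j$. So, the fundamental class of $X\rightarrow Y$ is
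\[\varphi(\xi,p)\mapsto\varphi(\xi,0)\,\kappa_1\cdots\kappa_m.\]
The immersion $Y\rightarrow\Spec R$ is a base change of the origin in $\bA^r$, and $\rho(B_a)=s_a$. So, its fundamental class is the standard map from the Koszul complex of $s$ to its \v{C}ech complex, which sends the generator to $1/(s_1\cdots s_r)$.
\end{example}

\subsection{Volumes}

Let $f\colon X\rightarrow T$ be a projective 2-quasi-smooth morphism. Choose a closed immersion $g\colon X\rightarrow T\times Q$ over $T$, with $Q$ smooth and projective. It is 2-quasi-smooth and $\cK_f=\cK_g\otimes\cK_Q$. We define
\[\int_f\colon f_*\cK_f\xrightarrow{\ \tau_g\ }\cO_T\otimes\RG(Q,\cK_Q)\longrightarrow\cO_T,\]
where the second map is the trace of Serre duality.

\begin{thm}\label{thm:integral}
The map $\int_f$ has the following properties.
\begin{enumerate}
\item It is independent of $g$.
\item It commutes with base change.
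\item If $h\colon T\rightarrow T'$ is projective and 2-quasi-smooth, then $\int_{hf}=\int_h\circ\,h_*(\int_f\otimes\,\cK_h)$.
\item If $f$ is quasi-smooth, it induces an isomorphism $\cK_f\cong f^!\cO_T$. For a smooth projective variety it is the trace of Serre duality.
\end{enumerate}
\end{thm}
\begin{proof}
For (1) it is enough to compare $g$ with an immersion $(g,\sigma)\colon X\rightarrow T\times Q\times Q'$. Factor the latter through the graph $X\rightarrow X\times Q'$ of $\sigma$. By Proposition \ref{prop:fubiniclosed}, we have to show that the fundamental class of the graph, followed by the trace along $Q'$, is the identity of $\cO_X$. This is a base change of the same statement for the diagonal of $Q'$. By Example \ref{ex:explicit} the fundamental class of the diagonal is the classical one, so the statement is the normalization of the trace.

Property (2) follows from Proposition \ref{prop:fubiniclosed}. So does (3), applied to the immersions $X\rightarrow T\times Q\rightarrow T'\times Q'\times Q$. Property (4) follows from Example \ref{ex:explicit}, the self-duality of the Koszul complex and Serre duality on $Q$.
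\end{proof}

\begin{defn}
Let $X$ be a projective 2-quasi-smooth derived scheme of dimension $0$. The \defterm{volume} of a volume form $\vol$ on $X$ is the number $\int_X\vol\in\bC$.
\end{defn}

There is also a version without properness. Let $X$ be 2-quasi-smooth of dimension $d$ and choose a closed immersion $g$ into a smooth variety $U$ of dimension $n$. The \defterm{period map} is the composite
\[\per\colon\rH^0(X,\det\bL_X)\xrightarrow{\ \tau_g\ }\rH^{n-d}_X(U,\Omega^n_U)\longrightarrow\rH^{2n-d}_X(U)=\rH^{\BM}_d(X).\]
If $X$ is projective and $d=0$, then $\int_X\vol$ is the degree of $\per(\vol)$.

\begin{example}\label{ex:sharp}
Let $T=\Spec\bC[t]$ and $X=\Spec\bC[t][p,\zeta]$, where $\deg p=-2$, $\deg\zeta=-3$ and $\delta\zeta=tp$. The morphism $X\rightarrow T$ is a closed immersion whose cotangent complex has amplitude $[-3,-2]$, and $dp\otimes(d\zeta)^{-1}$ is a relative volume form. Over $t\neq0$ the morphism is an isomorphism, and this form is $t^{-1}$ times the canonical one. Its volume would be $t^{-1}$, which is not regular at $0$. So, Theorem \ref{thm:integral} does not extend to amplitude $[-3,0]$.
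\end{example}

\section{Gaussian classes}\label{sect:Gaussian}

In this section we define the stationary phase expansion on an affine variety and compare it with the square root Euler class.

\subsection{Phases}

Let $S=\Spec R$ be a smooth affine variety with de Rham algebra $\Omega_S$. Fix vector bundles $E$ and $F$ on $S$ and a section $s$ of $E$. Let $r=\rk E$ and let $Z$ be the zero scheme of $s$. By \emph{shrinking} $S$ we mean replacing it by an affine \'etale neighborhood of $Z$. This does not change $\rH^\bullet_Z(S)$.

Let
\[\cW=\Omega_S[\xi,p,D\xi,Dp]\]
be the free cdga over $\Omega_S$ on the modules $E^\vee[1]$ and $F^\vee[2]$, with differential $D$. Let $\fn\subset\cW$ be the nilpotent dg ideal generated by $\Omega_S^{\geq1}$. There is a unique retraction $\rho\colon\cW\rightarrow\Omega_S$, since $\xi$ and $p$ have negative degrees.

Choose a derivation $\tilde\delta$ of $\Omega_S[\xi,p]$ of degree $1$ which extends the de Rham differential and satisfies $\tilde\delta\xi\equiv s$ modulo $\fn$. Put
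\[B=\tilde\delta\xi-D\xi,\qquad P=\tilde\delta p-Dp,\qquad\cW_0=\Omega_S[\xi,p,Dp].\]
The elements $B$ span a copy of $E^\vee$, and $\cW=\cW_0[B]$ as a graded algebra. Another choice of $\tilde\delta$ translates $B$ by elements of $\fn\cap\cW_0$.

Let $\Cech_B(\cW)$ be the \v{C}ech complex for local cohomology along $B=0$. Every derivation of $\cW$ acts on it by the Leibniz rule. In the \v{C}ech direction its cohomology is concentrated in degree $r$, so $\Cech_B(\cW)\simeq\cI[-r]$ with
\[\cI=\rH^r_{(B)}(\cW).\]
We think of elements of $\cI$ as distributions supported at $B=0$. Since $\rho(B)=s$, the retraction induces a map
\[\rho_*\colon\rH^0(\cI)\longrightarrow\rH^r_Z(S).\]

\begin{defn}
A \defterm{phase} is an element $W\in\cW$ of degree $0$ such that
\[W\equiv\tfrac12q(B)\pmod{\fn+(B)^3}\]
for a nondegenerate quadratic form $q$ on $E$, together with an orientation of $(E,q)$. We call $q$ the \defterm{Hessian} of $W$.
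\end{defn}

After shrinking $S$, it is enough to have nondegeneracy and an orientation along $Z$.

\'Etale locally choose an oriented orthonormal frame, so that $q=\sum_aB_a^2$, and set
\[\gamma=\frac{\epsilon_r}{B_1\cdots B_r}\in\cI,\qquad G=\exp\Big(-\frac\hbar2\sum_a\partial_{B_a}^2\Big)\gamma\in\cI[\![\hbar]\!].\]
Here $\epsilon_r$ is a nonzero constant which will be fixed in the proof of Proposition \ref{prop:Euler}. Both $\gamma$ and $G$ are independent of the frame. The series $G$ plays the role of $e^{q/2\hbar}$.

\begin{defn}
The \defterm{Gaussian} of the phase $W$ is
\[\Theta(W)=\exp\Big(\frac{W-\frac12q(B)}{\hbar}\Big)\,G\in\cI(\!(\hbar)\!).\]
\end{defn}

The series converges. Indeed, $\fn$ is nilpotent, and the coefficient of $\hbar^j$ in $G$ is killed by $(B)^{2j+1}$, so that $(B)^{3a}G$ is divisible by $\hbar^{\lceil3a/2\rceil}$.

\begin{lm}\label{lm:Gaussian}
Let $v$ be a $\bC$-linear derivation of $\cW$.
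\begin{enumerate}
\item We have $\hbar\,v(\Theta(W))=v(W)\,\Theta(W)$.
\item Suppose $v$ has degree $0$, kills $\cW_0$ and satisfies $v(B)\subset\fn$. Then $e^v(G)=e^{(e^v(q)-q)/2\hbar}\,G$. In particular, $\Theta(W)$ is independent of $\tilde\delta$.
\end{enumerate}
\end{lm}
\begin{proof}
By the Leibniz rule, (1) reduces to the equation $\hbar\,v(G)=\frac12v(q)\,G$. It is $\cW$-linear in $v$, and we may check it in an orthonormal frame. If $v$ kills all $B_a$, both sides vanish. For $v=\partial_{B_a}$ it follows from $B_a\gamma=0$ and $[B_a,\partial_{B_a}^2]=-2\partial_{B_a}$.

In (2) the derivation $v$ is nilpotent. By (1), both $e^{tv}(G)$ and $e^{(e^{tv}(q)-q)/2\hbar}\,G$ solve the equation $2\hbar\,\partial_ty=\partial_t(e^{tv}(q))\,y$ with $y(0)=G$, so they are equal. The series $e^v(G)$ is the one attached to the coordinates $e^v(B)$. This applies in particular to translations.
\end{proof}

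Suppose $W=D\lambda$. Taking $v=D$ we see that $\Theta(W)$ is a cocycle, so it has a class
\[[\Theta(W)]=\rho_*\Theta(W)\in\rH^r_Z(S)(\!(\hbar)\!).\]
This class is compatible with pullback along maps of smooth affine varieties. It is also unchanged by the map
\[\cW\longrightarrow\cW_E=\Omega_S[\xi,D\xi]\]
which kills $p$ and $Dp$, since this map preserves $\cW_0$, $B$, the Hessian and $\rho$.

\begin{lm}\label{lm:homotopy}
Let $D\lambda_0$ and $D\lambda_1$ be phases whose Hessians and orientations agree on $Z$. Then $[\Theta(D\lambda_0)]=[\Theta(D\lambda_1)]$.
\end{lm}
\begin{proof}
On $S\times\bA^1$ consider $\lambda=(1-t)\lambda_0+t\lambda_1$. The term of $D\lambda$ containing $dt$ lies in $\fn$. So, $D\lambda$ is a phase near $Z\times\bA^1$. Its class restricts to the two given classes at $t=0$ and $t=1$. These restrictions are equal by homotopy invariance of de Rham cohomology.
\end{proof}

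\subsection{The square root Euler class}

Suppose $(E,q)$ is an oriented orthogonal bundle and $s$ is isotropic. Modulo $\fn$ we have $D\xi=s-B$ and $DB=0$. So, $\lambda=-\frac12q(s+B,\xi)$ satisfies $D\lambda\equiv\frac12q(B)$ modulo $\fn$. We denote the class of its Gaussian by $\Theta(E,s)$. By Lemma \ref{lm:homotopy}, any other exact phase with this Hessian has the same class.

\begin{prop}\label{prop:Euler}
For a suitable choice of the constants $\epsilon_r$ we have
\[\Theta(E,s)=\hbar^{-k}\,\sqrt{e}(E,s)\cap[S]\]
if $r=2k$. If $r$ is odd, then $\Theta(E,s)=0$.
\end{prop}
\begin{proof}
The sections $us$, $u\in\bC^\times$, form a connected family with constant zero scheme. So, $\Theta(E,s)=\Theta(E,-s)$. If $r$ is odd, the automorphism $-1$ of $E$ reverses the orientation, and hence $\Theta(E,-s)=-\Theta(E,s)$. This proves the second claim.

Let $r=2k$. Both sides of the formula commute with pullback along maps of smooth affine varieties. Consider the variety of pairs $(x,\Lambda)$, where $\Lambda\subset E_x$ is a maximal isotropic subspace containing $s(x)$. It is projective and surjective over $S$. Over each component of $S$ choose a dominating component and resolve its singularities. By the projection formula with a power of a relatively ample class, pullback to the resulting variety is injective on cohomology with supports. This remains true after passing to an affine Jouanolou torsor \cite{Jou73}. So, we may assume that $E=\Lambda\oplus\Lambda^\vee$ and that $s$ is a section of $\Lambda$. Both sides change sign with the orientation, so we may assume that $\Lambda$ is positive.

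The pair $(E,s)$ is now pulled back from the total space of $\Lambda$ with its tautological section. There the cohomology with supports in degree $2k$ is spanned by the Thom class, which is $\sqrt{e}$ by (V1). The coefficient can be computed on one fiber. So, we may assume that $S=\bA^k$ and $s=(x,0)$.

Denote the generators of degree $-1$ by $\xi_j,\eta_j$, and put $b_j=x_j-D\xi_j$ and $\beta_j=-D\eta_j$. Take $\lambda=-\sum_jb_j\eta_j$. Then
\[D\lambda=\sum_j(b_j\beta_j-dx_j\,\eta_j),\qquad\Theta=\exp\Big(-\frac1\hbar\sum_jdx_j\,\eta_j\Big)\,G.\]
Rescaling $\eta$ and $\beta$ by the same factor is an automorphism of $\cW_E$ which commutes with $\rho$. So, only the invariant part of $\Theta$ contributes to the class. The term $\gamma$ of $G$ has weight $-k$ and the other terms have smaller weight, while the exponential has weights at most $k$. So, the invariant part is a nonzero constant times
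\[\epsilon_r\,\hbar^{-k}\prod_j\frac{dx_j\,\eta_j}{b_j\beta_j}.\]
In the \v{C}ech complex we have $D(dx_j\,\eta_j/b_j\beta_j)=\pm\,dx_j/b_j$, and $dx_j/b_j$ is closed. The two terms together form a total cocycle. The retraction sends $b_j$ to $x_j$ and $\beta_j$ to $0$, so it sends this cocycle to $\pm\,dx_j/x_j$. Taking the product over $j$ we obtain the class of the origin, up to sign. We choose $\epsilon_r$ so that the total constant is $1$.
\end{proof}

\begin{thm}\label{thm:Gaussianclass}
Let $W=D\lambda$ be any phase in $\cW$, with Hessian $q$. Then the cone $C_{Z/S}\subset E|_Z$ is isotropic and
\[[\Theta(W)]=\hbar^{-r/2}\,\sqrt{0^!_E}\,[C_{Z/S}],\]
where the right-hand side is zero for odd $r$.
\end{thm}
\begin{proof}
We may replace $\cW$ by $\cW_E$. For degree reasons, $\lambda\equiv\langle w(B),\xi\rangle$ modulo $\fn$ for a polynomial $w=w_0+w_1B+w_2(B,B)+\dots$ with values in $E^\vee$. So, $W\equiv\langle w(B),s-B\rangle$. Comparing the terms of degree at most $2$ in $B$ with the definition of a phase we get
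\[\langle w_0,s\rangle=0,\qquad\langle w_1B,s\rangle=\langle w_0,B\rangle,\qquad\tfrac12q(B)=-\langle w_1B,B\rangle+\langle w_2(B,B),s\rangle.\]
Put $q'(B)=-2\langle w_1B,B\rangle$. It agrees with $q$ on $Z$, and
\[q'(s)=-2\langle w_0,s\rangle=0.\]
The element $\lambda'=\langle w_0+w_1B,\xi\rangle$ satisfies $D\lambda'\equiv\frac12q'(B)$ modulo $\fn$. By Lemma \ref{lm:homotopy} we have $[\Theta(W)]=\Theta(E,s)$, where $E$ carries the form $q'$. We conclude by Proposition \ref{prop:Euler} and (V2).
\end{proof}

\section{Symplectic volumes}

In this section we prove the main theorem. Let $(X,\omega)$ be a $(-2)$-shifted symplectic derived scheme of dimension $d$ with a symplectic volume form $\vol_X$. Fix a closed immersion $X\rightarrow U$ into a smooth quasi-projective variety of dimension $n$.

\subsection{Charts}\label{sect:charts}

We represent $\cO_X$ by a sheaf $\cA$ of cdgas on $U$ which, as a graded algebra, is freely generated by finite sums of line bundles in negative degrees. To obtain it, start from any quasi-coherent model, such as the Thom--Sullivan complex of an affine cover, and adjoin generators degree by degree as in \cite[Section 2.7]{CK01}. Let $\DR(\cA)$ be the polynomial de Rham algebra of $\cA$ over $\bC$ with its Hodge filtration. Its quotient by $\Omega_U^{\geq1}$ is $\cD_{X/U}$.

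Let $\pi\colon S\rightarrow U$ be a Jouanolou torsor, i.e.\ an affine variety $S=\Spec R$ which is a torsor under a vector bundle on $U$. Put $Z=\pi^{-1}(t_0(X))$. Let $\cB=\Gamma(S,\Omega^\bullet_{S/U})$ be the relative de Rham algebra and $J=\cB^{\geq1}$, a nilpotent dg ideal with $\cB/J=R$. For a quasi-coherent complex $N$ on $X$ write $\cB\otimes N$ for the relative de Rham complex of $\pi^*N$. By the Poincar\'e lemma,
\begin{equation}\label{eq:Jouanolou}
\cB\otimes N\simeq\RG(X,N),\qquad\rH^\bullet_Z(S)\cong\rH^\bullet_X(U).
\end{equation}
Both statements survive shrinking $S$ around $Z$. We now construct an algebra $\cW$ and a phase in four steps.

\smallskip\noindent\emph{Step 1: generators.}
Put $F=\pi^*\Omega^1_U$. The symplectic form gives a surjection
\begin{equation}\label{eq:surjection}
F|_Z\longrightarrow\rH^0(\bL_X|_Z)\cong\rH^2(\bT_X|_Z)=\rH^2(\bT_{X/U}|_Z).
\end{equation}
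As $Z$ is affine, the two-term complex $\bT_{X/U}|_Z$ has a presentation $E\rightarrow F$ inducing \eqref{eq:surjection}. Indeed, given any presentation $E_1\rightarrow F_1$, lift \eqref{eq:surjection} to a map $F\rightarrow F_1$ and let $E$ be the kernel of $E_1\oplus F\rightarrow F_1$. The rank of $E$ is
\[r=2n-d.\]
After shrinking $S$, the bundle $E$ extends to $S$. Lemma \ref{lm:localmodel} gives a quasi-isomorphism $A=R[\xi,p]\rightarrow\pi^*\cA$. We write $s=\delta\xi$.

\smallskip\noindent\emph{Step 2: descent data.}
We claim that $C=\cB[\xi,p]$ has a differential $\delta$, extending that of $\cB$, and a map of cdgas $\phi\colon C\rightarrow\cB\otimes\cA$ over $\cB$ which reduces to $A\rightarrow\pi^*\cA$ modulo $J$.

Choose arbitrary lifts $\delta$ and $\phi$, and suppose that $\delta^2$ and $\delta\phi-\phi\delta$ vanish modulo $J^j$. Their reductions modulo $J^{j+1}$ form a cocycle in the cone of
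\[\Der_R(A,\Omega^j_{S/U}\otimes A)\longrightarrow\Der_R(A,\Omega^j_{S/U}\otimes\pi^*\cA).\]
This cone is acyclic, so we may correct $\delta$ and $\phi$ modulo $J^{j+1}$. The process stops because $J$ is nilpotent.

\smallskip\noindent\emph{Step 3: differential forms.}
Choose a splitting $\Omega^1_S=\pi^*\Omega^1_U\oplus\Omega^1_{S/U}$ and write $dx$ for the elements of the first summand. Lift $\delta$ to a derivation $\tilde\delta$ of $\Omega_S[\xi,p]$, and form $\cW$ and $\cI$ as in Section \ref{sect:Gaussian}. As a graded algebra,
\[\cW=C[dx,B,P].\]
We give $dx$, $B$ and $P$ \defterm{weight} $1$ and $C$ weight $0$. The projection $\cW\rightarrow C$ is a map of cdgas. So, the powers $\Fil^j$ of its kernel are dg ideals, and $D$ does not decrease the weight.

Let $\cV$ be the polynomial de Rham algebra of $\Gamma(S,\pi^*\cA)$ over $\bC$, filtered by the powers of the kernel of $\cV\rightarrow\cB\otimes\cA$. Pullback of forms gives a filtered map $\RG(U,\DR(\cA))\rightarrow\cV$. Lifting $\phi(\xi)$ and $\phi(p)$ to $\cV$ gives a filtered map $\cW\rightarrow\cV$. Modulo $J$, the latter is the quasi-isomorphism of Step 1 on $\gr^0$, the induced map of cotangent complexes on $\gr^1$, and its symmetric power on $\gr^j$. Therefore,
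\[\gr^j\cW\simeq\gr^j\cV=\cB\otimes\wedge^j\bL_X[-j].\]

\smallskip\noindent\emph{Step 4: the phase.}
The image of $\omega$ in the degree zero cohomology of the Hodge-completed de Rham complex is a locally constant function \cite{Bha12}. It vanishes, because its image in $\rH^0(X,\cO_X)$ does. So, $\omega$ is the boundary of a class in $\rH^{-1}(U,\DR(\cA)/\Fil^2)$; this argument is taken from \cite[Section 5]{BBJ19}. Transport this class to $\cW/\Fil^2$ and lift it to an element $\lambda\in\cW$ of degree $-1$. Then $W=D\lambda$ lies in $\Fil^2$, and its part $W_2$ of weight $2$ represents the two-form underlying $\omega$.

Reduce the coefficients of $W_2$ along $C\rightarrow\cO(Z)$. We obtain a symmetric quasi-isomorphism
\[(\iota^\vee,q,\iota)\colon\big(\pi^*T_U\rightarrow E\rightarrow F\big)\longrightarrow\big(F^\vee\rightarrow E^\vee\rightarrow\pi^*\Omega^1_U\big)\]
of complexes on $Z$ which represents $\omega^\sharp$. By the choice of \eqref{eq:surjection}, the maps $\iota$ and $\id$ agree after projecting to $\rH^0(\bL_X|_Z)$. So, $\iota-\id$ factors through a map $h\colon F\rightarrow E^\vee$. Lift $h$ to $S$ and regard it as an element of $\Fil^2$ of degree $-1$, bilinear in $P$ and $B$. Adding it to $\lambda$ with the appropriate sign changes the chain map by the symmetrized homotopy $h$. So, we may assume that $\iota=\id$ on $Z$.

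A quasi-isomorphism of these complexes which is an isomorphism on the outer terms is also an isomorphism in the middle. Therefore, $q$ is nondegenerate, and
\begin{equation}\label{eq:resolution}
\pi^*T_U\longrightarrow E\longrightarrow\pi^*\Omega^1_U
\end{equation}
is a self-dual resolution of $\bT_X|_Z$. The orientation of $X$ orients $E|_Z$. After shrinking $S$, the element $W$ is a phase, and the quadratic form $W_2$ is nondegenerate over $C$.

\begin{defn}
A \defterm{chart} for $X$ is the result $(S,\cW,W)$ of these four steps.
\end{defn}

\subsection{Berezinians}

We need to recognize $\det(\omega^\sharp)$ in a chart. It is not enough to do so on $t_0(X)$, because $\rH^0(X,\cO_X)$ may contain nilpotents coming from higher cohomology. In this subsection we replace $R$ by its henselization along $Z$, which does not change the cohomology of the complexes involved.

A \defterm{model} of $N\in\Perf(X)$ is a dg $C$-module $M$ which is finitely generated and projective as a graded module, with a map $M\rightarrow\cB\otimes N$ which is a quasi-isomorphism modulo $J$. Projective $\cO(Z)$-modules lift to $R$. So, the induction of Step 2 shows that models exist, that maps of perfect complexes lift to maps of models uniquely up to homotopy, and that fiber sequences lift to exact sequences. For instance, $\gr^1\cW[1]$ is a model of $\bL_X$.

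The Berezinian $\Ber(M)$ is an invertible $C$-module. It carries the differential induced by that of $M$ through the supertrace.

\begin{lm}\label{lm:Ber}
There is an isomorphism $\Ber(M)\simeq\cB\otimes\det(N)$ compatible with equivalences, fiber sequences and duals. For $N$ of amplitude $[-1,0]$, the generator \eqref{eq:generator} identifies it with the isomorphism of Lemma \ref{lm:topweight}.
\end{lm}
\begin{proof}
The Berezinian is functorial for isomorphisms of dg modules and multiplicative in exact sequences. Suppose $M$ is acyclic modulo $J$. Its reduction to $\cO(Z)$ is a split acyclic complex, so by Nakayama's lemma $M$ is freely generated by a graded summand $M'$ and by $\delta M'$. This gives a closed generator of $\Ber(M)$. Two choices of $M'$ are joined by linear interpolation over $C[t,dt]$, localized at elements which equal $1$ on $Z$. So, the cohomology class of the generator is well-defined. Applying this to cones, as in \cite{KM76}, makes $N\mapsto\Ber(M)$ a determinant functor on $\Perf(X)$.

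For a vector bundle $N$, both $\Ber(M)$ and $\cB\otimes\det(N)$ are the top exterior power. The isomorphism now follows from Proposition \ref{prop:detunique}. Its uniqueness gives the compatibility with duals. Finally, the generator \eqref{eq:generator} transforms by the inverse Berezinian, is multiplicative, and matches the above trivialization for acyclic complexes. So, it defines an isomorphism of determinant functors on complexes of amplitude $[-1,0]$, and the last claim follows from uniqueness as well.
\end{proof}

The weights of $\cI$ are at most $2n-r=d$. The part $\cI_d$ of weight $d$ is a subcomplex. It is locally generated over $C$ by $dx_1\cdots dx_n\,P_1\cdots P_n\,\gamma$, so it is the Berezinian of the model $\gr^1\cW[1]$. By Lemma \ref{lm:Ber} and \eqref{eq:Jouanolou},
\[\rH^0(\cI_d)\cong\rH^0(X,\det\bL_X).\]

\begin{prop}\label{prop:periodchart}
Under this isomorphism and \eqref{eq:Jouanolou}, the map $\rho_*\colon\rH^0(\cI_d)\rightarrow\rH^r_Z(S)$ is the period map.
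\end{prop}
\begin{proof}
Let $b$ be the de Rham differentials of the generators of $\cA$ of degree $-1$. They cut out $X\times\bA^1$ in the deformation to the normal bundle. So, $\cI_{X/U}$ is the \v{C}ech complex of the Rees algebra of $\cD_{X/U}$ with respect to $b$. The multiples of $\Omega^n_U$ in $\DR(\cA)$ form a subcomplex isomorphic to $\Omega^n_U[-n]\otimes\cD_{X/U}$. By definition, the period map is induced by the inclusion of the highest weight part of its \v{C}ech complex into $\Cech_b(\DR(\cA))$, followed by the retraction to $\Omega_U$.

Pull this back to $\cV$. On the level of Rees algebras there are maps
\[\Cech_B(\cW)\longrightarrow\Cech_B(\cV)\longleftarrow\Cech_{B,b}(\cV)\longrightarrow\Cech_b(\cV),\]
and they are compatible with the retractions to $\Omega_S$. Restrict them to the subcomplexes of multiples of $\pi^*\Omega^n_U$ and reduce modulo $J$. Then $B$ and $b$ become cocycles which cut out the same closed subset, so all four complexes compute $\pi^*(\Omega^n_U[-n]\otimes\cI_{X/U})$. Since $J$ is nilpotent, the maps are quasi-isomorphisms on these subcomplexes before reduction. The highest weight part of the first subcomplex is $\cI_d[-r]$. By Lemma \ref{lm:Ber}, its identification with $\det\bL_X$ is the one used in the definition of $\tau$.
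\end{proof}

\subsection{The main theorem}

\begin{thm}\label{thm:main}
Let $X$ be a quasi-projective $(-2)$-shifted symplectic derived scheme of dimension $d$ with a symplectic volume form $\vol_X$. In any chart we have an expansion into cocycles
\[\hbar^n\,\Theta(W)=\nu_0+\hbar\nu_1+\hbar^2\nu_2+\dots\]
with the following properties.
\begin{enumerate}
\item The class $\rho_*\nu_j\in\rH^{\BM}_d(X)$ is $[X]^{\vir}$ if $2j=d$, and it is zero otherwise.
\item The cocycle $\nu_0$ lies in $\cI_d$ and represents $c\cdot\vol_X$, where $c\neq0$ depends only on $n$ and $d$. If $d=0$, then $c=1$.
\end{enumerate}
Therefore, $\per(\vol_X)=[X]^{\vir}$ if $d=0$ and $\per(\vol_X)=0$ otherwise. If $X$ is projective and $d=0$, then
\[\int_X\vol_X=\deg\,[X]^{\vir}.\]
\end{thm}
\begin{proof}
We begin with the classes. The map from $\bL_X|_Z$ to the pullback of the truncated cotangent complex of $t_0(X)$ is given in our chart by $s$. So, the pullback of the intrinsic normal cone of $t_0(X)$ to the middle term of \eqref{eq:resolution} is $C_{Z/S}\subset E|_Z$. By (V3),
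\[\pi^*[X]^{\vir}=\sqrt{0^!_E}\,[C_{Z/S}].\]
As $n-r/2=d/2$, Theorem \ref{thm:Gaussianclass} gives
\begin{equation}\label{eq:class}
\hbar^n\,[\Theta(W)]=\hbar^{d/2}\,[X]^{\vir}.
\end{equation}

Next, give $\hbar$ weight $2$. Then $G$ is homogeneous of weight $-r$, the element $(W_2-\frac12q)/\hbar$ has weight $0$, and $(W-W_2)/\hbar$ has positive weight. So, the coefficient of $\hbar^j$ in $\Theta(W)$ has weight at least $-r-2j$, with equality only for the terms of $\Theta(W_2)$. The weights of $\cI$ are at most $2n-r$. Therefore, $\hbar^n\Theta(W)$ has no negative powers of $\hbar$, and its constant term $\nu_0$ lies in $\cI_d$ and depends only on $W_2$. Together with \eqref{eq:class} this proves (1).

Let us compute $\nu_0$. Denote the $2n$ odd variables $dx,P$ by $y$. Completing the square over $C$ we write
\[W_2=\tfrac12\,q(gB')+\tfrac12\,a(y).\]
Here $B'$ is a translate of $B$ by elements of $\fn$ which are linear in $y$, the matrix $g$ is congruent to $1$ modulo $J$, and $a$ is a quadratic form in the odd variables. The substitutions $B\mapsto B'$ and $B'\mapsto gB'$ are exponentials of derivations as in Lemma \ref{lm:Gaussian}(2). Therefore,
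\[\Theta(W_2)=e^{a(y)/2\hbar}\,G(gB').\]
The factor $\hbar^{-n}$ can only come from the top power of $a(y)$, and this power kills the translation. So,
\[\nu_0=\operatorname{Pf}(a)\,\det(g)^{-1}\,y_1\cdots y_{2n}\,\gamma.\]
The Berezinian of the matrix of $W_2$ is $\det(a)\det(g)^{-2}$. So, up to a constant depending only on $n$ and $r$, the square of $\nu_0$ is the Berezinian of the isomorphism defined by $W_2$. This isomorphism is a model of $\omega^\sharp$. By Lemma \ref{lm:Ber}, the class of $\nu_0^{\otimes2}$ is a constant multiple of $\det(\omega^\sharp)=\vol_X^{\otimes2}$.

A square root of a nonzero constant in the ring $\rH^0(X,\cO_X)$ is locally constant. So, the ratio $\nu_0/\vol_X$ is locally constant, and we may evaluate it at a closed point of $Z$. There $g=1$, the form $a$ is the pairing of $dx$ with $P$ given by $\iota=\id$, and $\gamma$ is determined by the orientation. So, the ratio is a constant $c$ which depends only on $n$ and $d$.

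By Proposition \ref{prop:periodchart} we have $c\cdot\per(\vol_X)=\rho_*\nu_0$. For $d=0$ apply this to a point $X\subset\mathbf{P}^n$ with the volume form $1$. Its volume is $1$ by Theorem \ref{thm:integral}, and its virtual class has degree $1$. Therefore, $c=1$. This proves (2), and the remaining claims follow.
\end{proof}

\begin{remark}
For $d>0$ the cocycle $\nu_{d/2}$ depends on the chart, but by the theorem its class does not. So, for projective $X$, every invariant $\int_{[X]^{\vir}}\alpha$ is obtained by pairing $\alpha$ with a single coefficient of the expansion of $e^{\omega/\hbar}$. This coefficient is a finite sum involving only the terms of $W$ of weight at most $d+2$.
\end{remark}

\section{Applications}

In this section we apply the preceding results to virtual counts and to torsion volume forms.

\subsection{Virtual counts}

The volume is defined without a symplectic structure. This allows us to deform a virtual count in non-symplectic directions.

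\begin{prop}\label{prop:families}
Let $f\colon X\rightarrow T$ be a projective 2-quasi-smooth morphism of dimension $0$ to a connected smooth variety, and let $\vol$ be a trivialization of $\det(\bL_f)$. There is a regular function on $T$ whose value is $\deg\,[X_t]^{\vir}$ at every point $t$ where $\vol|_{X_t}$ is a symplectic volume form for some $(-2)$-shifted symplectic structure on $X_t$. This function is constant if $T$ is projective, and it is zero if some fiber of $f$ is empty.
\end{prop}
\begin{proof}
Take the function $\int_f\vol$ and apply Theorems \ref{thm:integral}(2) and \ref{thm:main}. If one fiber is empty, then so is the general fiber, by properness.
\end{proof}

Kool, Oh, Rennemo and Thomas \cite{KORT25} give eight formulas for the multiplicity of an isolated zero of an isotropic section. The volume provides a closed algebraic one.

\begin{prop}\label{prop:residue}
Let $s=(s_1,\dots,s_{2n})$ be regular functions near $0\in\bA^n$ with $\sum_as_a^2=0$ and with an isolated common zero at $0$. Suppose $s_1,\dots,s_n$ is a regular sequence, which holds after a general orthogonal change of frame. Then
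\[\deg\sqrt{e}(\cO^{2n},s)=\pm\,i^{-n}\,\Res_0\frac{ds_{n+1}\wedge\dots\wedge ds_{2n}}{s_1\cdots s_n},\]
where the sign depends only on $n$ and the orientation.
\end{prop}
\begin{proof}
Let $\Spec R$ be a neighborhood of $0$ containing no other zero. Consider $X=\Spec R[\xi,p]$ with $\delta\xi_a=s_a$ and $\delta p_j=\kappa_j=\sum_a\xi_a\,\partial_js_a$. This is the Darboux model of \cite{BBJ19}. It is projective, its virtual class is $\sqrt{e}(\cO^{2n},s)$, and its symplectic volume form is a constant multiple of the coordinate one.

By Example \ref{ex:explicit}, the volume is obtained by mapping $\kappa_1\cdots\kappa_n$ to the \v{C}ech complex of $s_1,\dots,s_{2n}$. Project further to the \v{C}ech complex of $s_1,\dots,s_n$, which computes the same local cohomology. This selects the coefficient of $\xi_{n+1}\cdots\xi_{2n}$, which is the Jacobian of $s_{n+1},\dots,s_{2n}$. So, the formula holds up to a universal constant by Theorem \ref{thm:main}. The constant is determined by the section $s=(x,ix)$.
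\end{proof}

\subsection{Mapping stacks}

Let $Y$ be a projective quasi-smooth derived scheme. Its loop space $LY=\Map(S^1_\rB,Y)$ is projective and 2-quasi-smooth of dimension $0$. It carries the torsion volume form $\vol_{LY}$ of \cite{NS23}. The following trace argument is modeled on the case of smooth $Y$ treated by Kondyrev and Prikhodko \cite{KPr21}.

\begin{prop}\label{prop:loops}
We have $\int_{LY}\vol_{LY}=\pm\chi(Y,\cO_Y)$, where the sign depends only on $\dim Y$ and is $+$ if $\dim Y=0$. In particular, if $Y$ is a smooth projective variety, the volume of $\Map(T^2_\rB,Y)=L(LY)$ is the topological Euler characteristic of $Y$.
\end{prop}
\begin{proof}
The diagonal $\Delta\colon Y\rightarrow Y\times Y$ is 2-quasi-smooth, and the first projection identifies $\cK_\Delta$ with $\cK_Y^{-1}$. So, $\tau_\Delta$ gives a map $c\colon\Delta_*\cO_Y\rightarrow\cO_Y\boxtimes\cK_Y$. Let $V=\RG(Y,\cO_Y)$, which is a perfect complex. By the Fubini theorem, $(\id\otimes\int_Y)\circ c$ is the identity of $V$. As $c$ is linear over $V\otimes V$, the element $c(1)$ represents $\id_V$ under the pairing of $V$ with $\RG(Y,\cK_Y)$. Taking the trace we obtain
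\[\chi(V)=\int_Y\Delta^*c(1).\]
The projection $LY\rightarrow Y$ is the base change of $\Delta$ along itself. By Theorem \ref{thm:integral}, the right-hand side is therefore the volume of the form on $LY$ induced by $\cK_\Delta\otimes\cK_Y\cong\cO_Y$. By \cite[Proposition 5.3]{NS23} this form is $\vol_{LY}$, up to a universal sign which is fixed in dimension $0$ by the case of a point.

If $Y$ is smooth, then $LY$ is quasi-smooth of dimension $0$. The Hochschild--Kostant--Rosenberg theorem gives $\chi(LY,\cO_{LY})=\sum_{a,b}(-1)^{a+b}h^{a,b}(Y)$, which proves the last claim.
\end{proof}

Finally, let $M$ be a closed connected oriented smooth $4$-manifold and $G$ an adjoint semisimple group. Let $X\subset\Loc_G(M)$ be the open substack of irreducible local systems with trivial automorphism group. Restriction to the $1$-skeleton embeds $X$ as a closed derived subscheme in the smooth locus of the same kind in $[G^N/G]$, where $N$ is the number of $1$-cells in a cell structure with one vertex. So, $X$ is quasi-projective. It is $(-2)$-shifted symplectic of dimension $-\chi(M)\dim G$ \cite{PTVV}.

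Let $\vol_{\mathrm{BF}}$ be the torsion volume form on $X$. We define it using the simple structure compatible with Poincar\'e duality from \cite[Section 3.3]{NS23}, a volume form of norm $1$ on the Lie algebra, and a generator of the determinant of the integral homology of $M$.

\begin{prop}\label{prop:BF}
If $\chi(M)=0$, there is an orientation of $X$ and a fourth root of unity $\zeta$ such that $\per(\vol_{\mathrm{BF}})=\zeta\,[X]^{\vir}$. In particular, the torsion volume of an isolated flat connection is $\zeta$ times its virtual multiplicity, however degenerate the connection is. If $\chi(M)\neq0$, then $\per(\vol_{\mathrm{BF}})=0$.
\end{prop}
\begin{proof}
The intersection form of $M$ is unimodular, so the chosen generator has square $\pm1$. By \cite[Theorem 2.13]{NS23} we have $\vol_{\mathrm{BF}}^{\otimes2}=\pm\det(\omega^\sharp)$. So, $\vol_{\mathrm{BF}}$ is a fourth root of unity times a symplectic volume form, and Theorem \ref{thm:main} applies.
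\end{proof}

\end{document}
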